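\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\su}{\subseteq}
\newcommand{\Vm}{V_{\mathrm{mid}}}

\title{On Graham's rearrangement conjecture for trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Graham's rearrangement conjecture asks for an ordering of any set of nonzero residues modulo a prime in which the partial sums are distinct. It was recently proved for large sets, first modulo primes and then in all finite groups. We show that the linear order can be replaced by any rooted tree of polynomially small degree. Let $S$ be a set of $n$ non-identity elements of an arbitrary group, with $n$ large, and let $T$ be a rooted tree with $n$ vertices and maximum degree at most $n^c$. Then the elements of $S$ can be assigned bijectively to the vertices of $T$ so that the $n$ products along the paths from the root are distinct. Here $c>0$ is an absolute constant. The proof does not assume the case of paths.
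\end{abstract}

\section{Introduction}

Let $G$ be a group and let $S\su G\setminus\{1\}$ have size $n$. An ordering $s_1,\dots,s_n$ of $S$ is \emph{valid} if the products $s_1,\ s_1s_2,\ \dots,\ s_1\cdots s_n$ are distinct. The following conjecture is due to Graham \cite[p.~36]{G}; see also \cite[p.~95]{EG}.

\begin{conj}\label{conj:graham}
For every prime $p$, every set of nonzero elements of $\mathbb Z_p$ has a valid ordering.
\end{conj}

Small sets were handled by Kravitz \cite{Kr} and by Bedert and Kravitz \cite{BK}. Dense sets were handled by M\"uyesser and Pokrovskiy \cite{MP} and by Bedert, Buci\'c, Kravitz, Montgomery and M\"uyesser \cite{BBKMM}, and approximate versions appear in \cite{BFMPY,W}. Pham and Sauermann \cite{PS} used anticoncentration to cover the intermediate range, which proved the conjecture for all large primes. Large subsets of finite abelian groups were then treated by Kuang and Wang \cite{KW1} and by Nguyen, Tran and Vu \cite{NTV}. The most general result so far, again by Kuang and Wang \cite{KW2}, gives a valid ordering of every sufficiently large set of non-identity elements of a finite group.

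These theorems allow an arbitrary set of labels, but place the labels on a path. The problems on graceful and harmonious labellings, and the labelling problem behind Ringel's conjecture, allow an arbitrary tree, but take the labels from an interval or a whole group (see \cite{AAGH,MPS1,MPS2,MP2}). Here we allow both the set and the tree to vary.

Let $T$ be a rooted tree with $n$ vertices. Given a bijection $V(T)\to S$, multiply the labels along the path from the root to each vertex, including both ends. We call the bijection a \emph{valid labelling} if these $n$ products are distinct. For a path rooted at one end, this is a valid ordering.

\begin{thm}\label{thm:main}
There are absolute constants $c>0$ and $n_0$ with the following property. Let $G$ be any group and let $S\su G\setminus\{1\}$ have size $n\ge n_0$. Then every rooted tree with $n$ vertices, each having at most $n^c$ children, has a valid labelling by $S$.
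\end{thm}

For paths, this recovers the main theorem of \cite{PS} and its extension to all finite groups \cite{KW2}. The closest result for trees that we know of is by M\"uyesser and Pokrovskiy \cite{MP2}. It concerns bounded degree trees whose edges are labelled by sums, using almost all elements of an abelian group. Their Example~1.8 shows that some degree bound is necessary in Theorem~\ref{thm:main}: for $S=\mathbb Z_2^k\setminus\{0\}$, a path with three edges and $2^k-5$ further leaves at one end has no valid labelling. We have not tried to optimize $c$. Our theorem also says nothing about $n<n_0$, so Conjecture~\ref{conj:graham} remains open for finitely many primes.

The Cayley digraph $\operatorname{Cay}(G,S)$ has an arc $u\to us$ of colour $s$ for all $u\in G$ and $s\in S$. Theorem~\ref{thm:main} says that it contains a copy of $T$, directed away from the root, with no repeated colour. The left translates of this copy give a decomposition.

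\begin{cor}
Let $G$, $S$ and $T$ be as in Theorem~\ref{thm:main}, with $G$ finite. Then the arcs of $\operatorname{Cay}(G,S)$ can be partitioned into one colour class and $|G|$ copies of $T$, each directed away from its root.
\end{cor}

Our main tool is a random embedding process, analysed in Theorem~\ref{thm:process}. Each colour and each group element carries a weight, and each weight is a martingale. The process needs no expansion or density in the Cayley digraph. It also gives a lower bound for the chance that a group element stays unused, in terms of the numbers of solutions to $ss'=z$.

We then distinguish three cases. If $S$ is close to a subgroup, we finish with two theorems from \cite{MP}. Otherwise the process leaves unused elements next to every vertex. If some $g\ne1$ has many representations $g=aa'$, these unused elements let us exchange the leftover colours for such pairs $(a,a')$, which we can absorb. If there is no such $g$, short random products are anticoncentrated, and we use up $S$ in random portions of decreasing size.

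Several ingredients have precedents. Martingale weights are standard in the semi-random method (see \cite{MR}), and trees were labelled by a random process in \cite{AAGH}. Our treatment of sets close to a subgroup follows the plan of \cite{MP2}. Pairs with a common product are used for absorption in \cite{BBKMM}, and we arrange them using Montgomery's template \cite{M}. The use of anticoncentration in this problem comes from \cite{PS}.

\paragraph{Notation.} We write $x^-$ for the parent of a vertex $x$, and $S_1=S\cup\{1\}$. An \emph{embedding} of $T$ is an injection $\phi:V(T)\to G$ for which the elements $\phi(x^-)^{-1}\phi(x)$ are distinct members of $S$. We call $\phi(x)$ the \emph{position} of $x$ and $\phi(x^-)^{-1}\phi(x)$ its \emph{colour}. An embedding gives a valid labelling, in which the root receives the one unused colour.

Throughout, $n$ is large and implicit constants are absolute. An event holds \emph{with high probability} if it fails with probability $o(1)$, and \emph{with overwhelming probability} if it fails with probability $n^{-\omega(1)}$. A \emph{$p$-random} subset contains each element independently with probability $p$. Disjoint random subsets are obtained by assigning each element independently to at most one of them. For a subset $X$ of a finite group $H$, we write $\Sigma(X)$ for its sum in the abelianization of $H$.

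\paragraph{Organization.} Section~\ref{sec:prelim} collects elementary facts and quoted results. Section~\ref{sec:process} analyses the weighted process, and Section~\ref{sec:complete} applies it to the first two cases. Section~\ref{sec:final} treats the third case and proves Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

With $K$ as in Theorem~\ref{thm:match} below, set
\[
\gamma=10^{-4},\qquad c=\min\{10^{-15},\gamma/(10K)\},\qquad \delta=n^{-\gamma},\qquad \Delta=n^c.
\]
From now on $G$, $S$ and $T$ are as in Theorem~\ref{thm:main}.

\begin{fact}\label{fact:mart}
Let $Z_1,\dots,Z_n$ be adapted to a filtration, and let $E_i$ be the conditional expectation of $Z_i$ given the past. With overwhelming probability the following hold for all $j$.
\begin{enumerate}
\item[(a)] If always $|Z_i|\le n^{0.09}$, then $|\sum_{i\le j}(Z_i-E_i)|\le n^{0.6}$.
\item[(b)] If always $0\le Z_i\le L$, then $\sum_{i\le j}Z_i\le 2\sum_{i\le j}E_i+L\log^2n$.
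\end{enumerate}
\end{fact}
\begin{proof}
Part (a) is Azuma's inequality. For (b), the bound $e^x\le1+2x$ on $[0,1]$ shows that $\exp(\sum_{i\le j}(Z_i-2E_i)/L)$ is a supermartingale. Now apply Markov's inequality.
\end{proof}

We will need such estimates for quantities indexed by all $u\in G$, although $G$ may be infinite. In each application there is a fixed set $\Gamma$ of size $n^{O(1)}$. We say that $u$ \emph{wakes up} when it first belongs to $Y\Gamma$, where $Y$ is the set of positions occupied so far. Until then, the quantity will not depend on $u$. Only $n^{O(1)}$ elements ever wake up, and we list them in order of waking. The $k$-th element is known at the time it wakes, so we may apply Fact~\ref{fact:mart} from that time on and take a union bound over $k$. We call this a \emph{local union bound}.

Order $V(T)$ by depth-first search from the root, visiting the children of each vertex in increasing order of the sizes of their subtrees.

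\begin{fact}\label{fact:dfs}
This order has the following properties.
\begin{enumerate}
\item[(a)] Only $O(\log n)$ vertices of any initial segment have a child outside that segment.
\item[(b)] Only $O(\Delta\sqrt n)$ vertices come more than $\sqrt n$ places after their parent.
\item[(c)] For $1\le k\le n$, some vertex has a subtree which is a final segment of size between $k$ and $2\Delta k$.
\end{enumerate}
\end{fact}
\begin{proof}
The vertices in (a) lie on the path from the root to the last vertex of the segment. Whenever this path leaves one of them, it enters a child other than the last, so the subtree size at least halves.

For (b), call a vertex big if its subtree has size at least $(\sqrt n-1)/\Delta$. A vertex as in (b) is big and has an earlier big sibling. The big vertices form a tree with $O(\Delta\sqrt n)$ leaves, and in any tree the vertices with an earlier sibling are fewer than the leaves.

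For (c), start at the root and move to the last child for as long as its subtree has size at least $k$.
\end{proof}

Call $s\in G$ a \emph{near-symmetry} if $|sS\cap S|\ge(1-\delta)n$. The next fact is standard.

\begin{fact}\label{fact:subgroup}
If at least $(1-\delta)n$ elements of $S$ are near-symmetries, then there is a subgroup $H$ with $|S\setminus H|\le\delta n$ and $|H|\le(1+3\delta)n$.
\end{fact}
\begin{proof}
Let $A_j=\{h:|hS\cap S|\ge(1-j\delta)n\}$. Then $A_j^{-1}=A_j$ and $A_iA_j\su A_{i+j}$. Also $|A_j|\le n/(1-j\delta)$ for $j\le5$, because $\sum_h|hS\cap S|=n^2$. For $h\in A_4$, the subsets $hA_1$ and $A_1$ of $A_5$ must therefore intersect, so $h\in A_2$. Hence $A_2A_2\su A_2$, and we can take $H=A_2$.
\end{proof}

\begin{fact}\label{fact:template}
For large $h$ and $0\le t\le h$, there is a bipartite graph of maximum degree at most $100$, with parts of sizes $3h$ and $3h+t$, having the following property. The second part contains $h+t$ \emph{flexible} vertices, and deleting any $t$ of these leaves a graph with a perfect matching.
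\end{fact}
\begin{proof}
The case $t=h$ is \cite[Lemma 10.7]{M}. In general, delete $h-t$ flexible vertices from that graph.
\end{proof}

Finally, we quote two results of M\"uyesser and Pokrovskiy. In both, $H$ is a group of order $N\to\infty$.

\begin{thm}[{\cite[Section 4]{MP}}]\label{thm:match}
There is an absolute constant $K\ge1$ with the following property. Let $N^{-1/K}\le p\le1/2$, let $V,V'\su H$ be disjoint $p$-random sets, and let $R\su H$ be an independent $p$-random set. With high probability the following holds. Suppose that $X,X',Z\su H\setminus\{1\}$ have equal sizes, that $\Sigma(X')-\Sigma(X)=\Sigma(Z)$, and that
\[
|X\triangle V|+|X'\triangle V'|+|Z\triangle R|\le p^KN/\log^KN.
\]
Then there is a bijection $\psi:X\to X'$ with $\{x^{-1}\psi(x):x\in X\}=Z$.
\end{thm}

This is a case of the general form of their main theorem, which allows three dependent $p$-random sets as long as they contain disjoint symmetric $q$-random subsets. It applies to $V$, $R$ and $(V')^{-1}$ with $q=p^2/3$, since each of these sets contains a given pair $\{g,g^{-1}\}$ with probability at least $p^2$.

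\begin{thm}[{\cite[Lemma 6.21]{MP}}]\label{thm:paths}
Fix $\eta>0$. Let $p=1/10$, $t=\lceil\log^7N\rceil$ and $q=p/(t-1)$. Let $V_1,V_2,\Vm\su H$ be disjoint random sets with densities $q,q,p$, and let $R\su H$ be an independent $tq$-random set. With high probability the following holds. Let $X_1,X_2,X_{\mathrm{mid}}\su H$ be disjoint and let $Z\su H\setminus\{1\}$. Suppose that these four sets have sizes $\ell,\ell,(t-1)\ell,t\ell$, that they differ from $V_1,V_2,\Vm,R$ in at most $N^{1-\eta}$ elements each, and that $\Sigma(X_2)-\Sigma(X_1)=\Sigma(Z)$. Then for every bijection $\psi:X_1\to X_2$ there are vertex-disjoint directed paths with $t$ arcs in $\operatorname{Cay}(H,Z)$, one from $x$ to $\psi(x)$ for each $x\in X_1$, whose interior vertices lie in $X_{\mathrm{mid}}$ and which together use every colour once.
\end{thm}

For this form of the error term, see also the appendix of \cite{BBKMM} and \cite[Section 3.1]{MP2}.

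\section{Almost complete embeddings via martingale weights}\label{sec:process}

Let $C\su S$ have size $m\ge n/2$. For $z\in G$, let $r(z)=|C\cap zC^{-1}|$ be the number of solutions to $ss'=z$ in $C$. The \emph{items} of the process are the colours $s\in C$ and the positions $v$. A colour and a position are different items even if they are equal in $G$. We use two settings.
\begin{enumerate}
\item[(I)] The positions form one class $V_1=G$ with density $p_1=1$. We put $\beta=n^{-20\gamma}$.
\item[(II)] The positions form a subgroup $H\supseteq C$ of order at most $2n$. It contains at most three disjoint classes $V_i$, with given numbers $p_i\in[n^{-\gamma},1]$ called their densities. We put $\beta=0$.
\end{enumerate}

The \emph{steps} are some of the non-root vertices of $T$, taken in depth-first order. The first $\lfloor\beta n\rfloor$ steps are \emph{early}. Each step $x$ comes with the following data.
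\begin{itemize}
\item It has a class $V(x)$, and it is either \emph{paid} or \emph{unpaid}.
\item It has a \emph{shape} $D_x\su S_1^2$ with $1\in D_x$ and $|D_x|\le102$. We require $D_x=\{1\}$ unless $x$ is early. The root also has shape $\{1\}$.
\item It has a \emph{predecessor} $y(x)$, which is the root or an earlier step, and an element $e_x\in D_{y(x)}$. The \emph{base} of $x$ will be $u_x=\phi(y(x))e_x$.
\end{itemize}
Call $x$ \emph{regular} if it is not early, and $y(x)$ is a step of shape $\{1\}$ performed at most $\sqrt n$ steps before $x$. We assume the following.
\begin{enumerate}
\item[(A1)] Each vertex is the predecessor of at most $2\Delta$ steps.
\item[(A2)] All but $O(\Delta\sqrt n)$ steps are early or regular.
\item[(A3)] Each $b\in C$ lies in $D_x^{-1}D_x$ for at most $\sqrt n$ steps $x$.
\end{enumerate}

Each colour starts with weight $\alpha(s)=1$. Each position in $V_i$ starts with weight $w(v)=1/p_i$, and positions in no class have weight $0$. We put the root at position $1$, declare that position \emph{hit}, and set its weight to $0$.

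For a step $x$, let $w_x$ be $w$ on $V(x)$ and $0$ elsewhere. For $s\in C$, let $\alpha_x(s)=\alpha(s)$ if $x$ is paid and $\alpha_x(s)=1$ otherwise. Put $\alpha_x=0$ outside $C$. At step $x$ we choose $s\in C$ with probability
\[
\frac1{\Omega_x}\,\alpha_x(s)\prod_{d\in D_x}w_x(u_xsd),
\]
where $\Omega_x$ is the normalizing sum, and set $\phi(x)=u_xs$. The step hits the positions in $u_xsD_x$, and it hits the colour $s$ if it is paid. Hit items get weight $0$, so no item is hit twice. The weight of every other item is divided by $1-\pi$, where $\pi$ is the conditional probability that this step would hit it. We stop before step $x$ if $\Omega_x<m/2$ or if some weight exceeds $W=n^{1/100}$.

We will follow three kinds of sums. For steps $x,y$, a position $u$, a colour $b$ and $z\in C^2$, put
\begin{align*}
\Phi_1&=\sum_{s\in C}\alpha_y(s)w_y(us),\\
\Phi_2&=\sum_{s\in C}\alpha_y(s)w_y(us)w_x(usb),\\
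\Phi_3&=\sum_{s,s'\in C:\ ss'=z}\alpha_y(s)w_y(us)\alpha_x(s').
\end{align*}
In $\Phi_3$ we omit the terms with $s=s'$ if both $x$ and $y$ are paid. Our last assumption is automatic in setting (I).
\begin{enumerate}
\item[(A4)] With the starting weights, $|\Phi_1-m|\le n^{0.7}$, $\Phi_2\le m+n^{0.7}$ and $\Phi_3\le r(z)+n^{0.7}$.
\end{enumerate}

\begin{thm}\label{thm:process}
With overwhelming probability, the process can stop only because some weight exceeds $W$, and the following bounds hold after every step. If $P$ paid steps have been performed, then every colour $b$ not yet hit satisfies
\begin{equation}\label{eq:colour}
\frac1{\alpha(b)}\ge1-\frac Pm-O(\beta^2)-n^{-1/4}.
\end{equation}
Every position $v\in V_i$ not yet hit satisfies
\begin{equation}\label{eq:position}
\frac1{w(v)}\ge p_i-\sum_x\frac{r(u_{y(x)}^{-1}v)}{m^2}-O(\beta)-n^{-1/4},
\end{equation}
where $x$ runs over the regular steps of class $V_i$ performed so far.
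\end{thm}

We first look at the early steps, which exist only in setting (I). While all weights are at most $2$, each item is hit with probability $O(1/m)$ per step. By induction, all weights stay below $1+O(\beta)$ during the early steps. Only $O(\beta n)$ items are hit, and the others have weight at least $1$, so $\Omega_x\ge m-O(\beta n)$. An early step therefore hits a given colour with probability at most $(1+O(\beta))/m$, and a given position with probability $O(1/m)$. Any later step hits a given item with probability at most $2W^2/m$.

A \emph{test sum} is a sum of at most $n$ monomials, each the product of the weights of at most five distinct items, with no item in more than five monomials. It is \emph{simple} if each monomial has at most three factors, and there is $b\in C$ such that any two positions in a common monomial have the form $v,vb$. The sums $\Phi_1,\Phi_2,\Phi_3$ are simple.

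\begin{lem}\label{lem:sums}
Fix a family of $n^{O(1)}$ test sums. In setting (I), assume that their positions lie in $S_1^3$, and add to the family all sums obtained by translating the positions on the left by an element $u\in G$. With overwhelming probability, no sum in the family ever falls more than $n^{0.7}$ below its starting value, and no simple one ever rises more than $n^{0.7}$ above it.
\end{lem}
\begin{proof}
Fix a test sum. A step, or the placement of the root, kills $O(1)$ monomials, each of size at most $W^5$. A step multiplies each other monomial by $1+O(W^2/m)$. So the sum changes by $O(W^7)$ at each step. By Fact~\ref{fact:mart}(a), it suffices to bound the total of the expected changes.

Consider a monomial whose items are hit with probabilities $\pi_1,\pi_2,\dots$. In expectation it is multiplied by $\mathbb P[\text{none is hit}]/\prod(1-\pi_i)$. By the Bonferroni inequalities, this factor lies between
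\[
1-O(W^4/m^2)\qquad\text{and}\qquad 1+O\big(W^4/m^2+\mathbb P[\text{two of its items are hit}]\big).
\]
Over all monomials and steps, the terms $W^4/m^2$ contribute $O(W^9)$. This gives the lower bound.

For a simple sum, the remaining contribution of a step is $O(W^3)$ times the probability that it hits some monomial twice. No step hits two colours. By (A3), at most $\sqrt n$ steps can hit two positions of one monomial. It remains to consider a colour and a position.

Let $\nu_x(u')$ be the number of $s\in C$ such that some monomial contains both the colour $s$ and a position in $u'sD_x$. Each $s$ is counted for $O(1)$ values of $u'$, so $\sum_{u'}\nu_x(u')=O(m)$. Step $x$ hits a colour and a position of one monomial with probability at most
\[
q_x=\min\{1,\,2W^2\nu_x(u_x)/m\}.
\]
Unless $y(x)$ is the root, $u_x$ is determined at step $y(x)$ and takes each value with conditional probability $O(W^2/m)$. Just before that step, $q_x$ thus has expectation $O(W^4/m)$. Grouping the steps by their predecessors, (A1) and Fact~\ref{fact:mart}(b) give $\sum_xq_x=O(W^4+\Delta\log^2n)$. The expected changes therefore total $O(W^3\sqrt n)$, which gives the upper bound.

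In setting (II), an ordinary union bound finishes the proof. In setting (I) we use a local union bound with $\Gamma=(S_1\cup S^{-1})^9$. Until $u$ wakes up, all position weights in its sums equal $1$. The resulting sums involve only colours and do not depend on $u$, and the argument above applies to them from the start. Also, $q_x$ can be nonzero only if $u$ was awake before step $y(x)$, or from the start when $y(x)$ is the root.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:process}]
By Lemma~\ref{lem:sums}, we may assume that the bounds in (A4) hold throughout, with $2n^{0.7}$ in place of $n^{0.7}$. In particular $\Omega_x=m+O(n^{0.7})$ when $D_x=\{1\}$. Together with our estimate for the early steps, this rules out $\Omega_x<m/2$.

Suppose that an item survives a step which would hit it with probability $\pi$. The reciprocal of its weight then decreases by $\pi$ divided by the weight. For a step $x$ of shape $\{1\}$, this decrease is
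\begin{equation}\label{eq:decrease}
\frac{w_x(u_xb)}{\Omega_x}\quad\text{for a colour $b$},\qquad
\frac{\alpha_x(u_x^{-1}v)}{\Omega_x}\quad\text{for a position $v\in V(x)$},
\end{equation}
except that an unpaid step does not affect colours. An early paid step contributes at most $(1+O(\beta))/m$ for a colour. The early steps together contribute $O(\beta)$ for a position. By (A2), the steps that are neither early nor regular contribute $O(\Delta W/\sqrt n)$ in total.

Now let $x$ be regular and put $y=y(x)$, so that $u_x=\phi(y)$. Use primes for the weights just before step $y$. Between steps $y$ and $x$, weights grow by a factor of at most $1+O(W^2/\sqrt n)$. Up to a factor $1+O(n^{-0.3})$, the quantities in \eqref{eq:decrease} are therefore at most
\[
\frac{w'_x(\phi(y)b)}m\qquad\text{and}\qquad\frac{\alpha'_x(\phi(y)^{-1}v)}m.
\]
We replace the second numerator by $0$ if $x$ and $y$ are both paid and $\phi(y)^{-1}v$ is the colour hit by $y$.

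Both numerators are determined at step $y$. Their conditional expectations are $\Phi_2/\Omega_y$ and $\Phi_3/\Omega_y$, evaluated at $u=u_y$ and $z=u_y^{-1}v$, where $\Phi_3=0$ if $z\notin C^2$. These are at most
\[
1+O(n^{-0.3})\qquad\text{and}\qquad r(u_y^{-1}v)/m+O(n^{-0.3}).
\]
Group the numerators by $y$ and apply Fact~\ref{fact:mart}(a), with a union bound over $b$ and a local union bound over $v$. At any time, at most $\sqrt n$ regular steps are still waiting after their predecessor has been performed, and these contribute $O(n^{-1/2})$. Summing the decreases gives \eqref{eq:colour} and \eqref{eq:position}.
\end{proof}

\section{Combinatorial completion arguments}\label{sec:complete}

We now apply Theorem~\ref{thm:process} twice. Unless stated otherwise, a step $x$ is paid and has $D_x=\{1\}$, $y(x)=x^-$ and $e_x=1$.

\begin{prop}\label{prop:subgroup}
Suppose that there is a subgroup $H$ with $|S\setminus H|\le\delta n$ and $|H|\le(1+3\delta)n$. Then $T$ has an embedding.
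\end{prop}
\begin{proof}
Let $N=|H|$. Then $N=n+O(\delta n)$ and $|H\setminus S|=O(\delta n)$. Take a subtree $U$ from Fact~\ref{fact:dfs}(c) with $k=n^{1-\gamma/2}$. Put $T_0=T-U$ and $\mu=n^{1-2\gamma/3}$.

\emph{Reserving part of the tree.} We choose $\ell=\lfloor qN-\mu\rfloor$ vertex-disjoint downward paths in $T_0$, each with $t$ edges and avoiding the root, in one of two ways.
\begin{enumerate}
\item[(a)] Suppose that $T_0$ has at least $n/\log^9n$ leaves. Put $t=1$ and $p=q=1/(\Delta\log^{10}n)$, and choose edges ending in leaves of $T$.
\item[(b)] Otherwise take $p,t,q$ as in Theorem~\ref{thm:paths}, and choose paths whose interior vertices have exactly one child in $T$. This is possible because all but $O(n/\log^9n)$ vertices of $T_0$ have exactly one child in $T$, and these vertices form $O(n/\log^9n)$ paths.
\end{enumerate}

\emph{Reserving part of the group.} Take disjoint random subsets of $H$: a $q$-random set $V_1$, a $p$-random set $\Vm$, and in case (b) also a $q$-random set $V_2$. Their complement $V_0$ has density $1-(t+1)q$. Let $R$ be an independent $tq$-random subset of $H$. Put $C=(S\cap H)\setminus R$ and $V^+=\Vm\cup(G\setminus H)$.

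Call $z\in H$ \emph{degenerate} if it has more than $\sqrt n$ square roots in $H$. There are at most $2\sqrt n$ such elements. By the bounded differences inequality, the following hold with high probability.
\begin{enumerate}
\item[(R1)] Each random set has size within $n^{0.6}$ of its mean, and (A4) holds for the classes $V_i$. In particular $m=(1-tq)N+O(\delta n)$.
\item[(R2)] For non-degenerate $z$, we have $r(z)\le(1+O(\delta))m^2/N$.
\item[(R3)] For $u\in G$ and $b\in S_1$, at least $p^3N/2$ elements $a\in R$ satisfy $ua,uab\in V^+$.
\item[(R4)] For $u\in G$ and non-degenerate $z$, at least $p^3N/2$ elements $a\in R$ satisfy $ua\in V^+$ and $a^{-1}z\in R\setminus\{a\}$.
\end{enumerate}
In (R3) and (R4), the conditions on positions are automatic unless $u\in HS_1^{-1}H$, so there are only $n^{O(1)}$ events. Fix an outcome for which these properties hold, together with the conclusion of Theorem~\ref{thm:match} for $V_1,\Vm,R$ in case (a), or of Theorem~\ref{thm:paths} with $\eta=\gamma/3$ in case (b).

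\emph{Running the process.} We use setting (II). The steps are the non-root vertices of $T_0$, except for the chosen leaves in case (a) and the interior vertices of the chosen paths in case (b). The first vertex of each chosen path has class $V_1$. In case (b), the last vertex has class $V_2$, is unpaid, and has the first vertex as its predecessor. All other steps have class $V_0$. Assumptions (A1) and (A3) are clear, and (A2) follows from Fact~\ref{fact:dfs}(b).

For each $v$, only $O(\Delta^2\sqrt n)$ terms of \eqref{eq:position} have a degenerate argument. By (R2), the right side of \eqref{eq:position} is at least $p_i-n_i/N-O(\delta)$, where $n_i$ is the number of steps of class $V_i$. For $i\ne0$ we have $n_i=\ell\le qN-\mu$. Also
\[
n_0\le n-|U|-(t+1)\ell\le(1-(t+1)q)N-|U|/2,
\]
and the number of paid steps is at most $n-|U|-t\ell\le m-|U|/2$. So all weights stay below $n^\gamma$, and some run of the process performs every step. Fix such a run.

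\emph{Embedding $U$.} Choose $|S\setminus H|$ vertex-disjoint edges in $U$ that avoid its last two vertices. This is possible since $|U|/\Delta\gg\delta n$. Assign the colours in $S\setminus H$ to the lower ends of these edges. Embed $U$ greedily in $V^+$, giving the other vertices colours in $R\cap S$ and placing the two ends of each chosen edge together. By (R3), there are at least $p^3N/2-O(|U|)$ choices each time.

Each chosen edge has an end outside $H$, and $n\le N-1+|S\setminus H|$. So if $\ell'$ vertices of $T$ remain to be placed, at least $\ell'+1$ positions in $H$ are unused. There are exactly $t\ell+1$ unused colours, all in $H$. The unused positions in $H$ differ from $\Vm$ in $O(|U|)$ elements, and the unused colours differ from $R$ in $O(|U|)$ elements. The set $X_1$ of positions of first vertices differs from $V_1$ in $O(\mu)$ elements. In case (b), the same holds for the set $X_2$ of positions of last vertices and $V_2$. By the choice of $c$, these errors are small enough for Theorems~\ref{thm:match} and \ref{thm:paths}. It remains to arrange the condition on sums.

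In case (a), keep any $\ell+1$ unused positions in $H$. We must discard one of them, $v$, and one unused colour $b$. The condition on sums prescribes the image of $vb^{-1}$ in the abelianization. Let $z\in H$ have this image. By (R3), there is an unused colour $b$ such that $v=zb$ is one of the positions we kept. Theorem~\ref{thm:match} now places the remaining leaves.

In case (b), we choose the colours $a_1,a_2$ of the last two vertices of $U$ together with the discarded colour $b$. The condition on sums prescribes the image of $a_1a_2b$ in the abelianization. Let $z\in H$ have this image. Choose $a_1$ so that $a_1^{-1}z$ is non-degenerate. By (R4), we can then choose $a_2$ so that $b=a_2^{-1}a_1^{-1}z$ is another unused colour. Keep any $(t-1)\ell$ unused positions in $H$ and apply Theorem~\ref{thm:paths}.
\end{proof}

Call $g\ne1$ \emph{popular} if $g=aa'$ for at least $n^{1-10\gamma}$ ordered pairs of distinct elements $a,a'\in S$.

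\begin{prop}\label{prop:popular}
Suppose that some $g$ is popular and that at least $\delta n$ elements of $S$ are not near-symmetries. Then $T$ has an embedding.
\end{prop}

We need a way to cut a tree into small pieces. A \emph{twin block} is a pair of siblings. A \emph{connected block} is a subtree with between two and five vertices, consisting of a top vertex, some of its children, and at most one of its grandchildren.

\begin{lem}\label{lem:blocks}
Let $U$ be the subtree of a vertex of $T$, with $|U|\ge4\Delta$. After removing nothing, or the top vertex, or the top vertex and one child, we can partition $U$ into blocks, of which $\Omega(|U|/\Delta^2)$ have at least three vertices.
\end{lem}
\begin{proof}
Work upwards. Each vertex $y$ passes to its parent a piece which is empty, or $\{y\}$, or $y$ together with one child. At $y$, as long as more than two one-vertex pieces remain, combine two of them into a twin block. If there are two-vertex pieces, make all but one of them into blocks. Let $Z$ consist of $y$ and the remaining pieces. If $|Z|\le2$, pass up $Z$. Otherwise make $Z$ a block and pass up the empty piece.

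Let $y,x,x'$ be a downward path. If neither $x$ nor $x'$ is the top of a block with at least three vertices, then $x'$ passes up one vertex and $x$ passes up two. In that case $y$ is the top of such a block. At least $(|U|-1-\Delta)/\Delta^2$ vertices $y$ have a grandchild, and each block arises from at most three of them.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:popular}]
Put $\beta=n^{-20\gamma}$ and $h=\lfloor n^{1-21\gamma}\rfloor$. Take $U$ from Fact~\ref{fact:dfs}(c) with $k=n^{1-39\gamma}$, and apply Lemma~\ref{lem:blocks}. If there are $t$ blocks with $F$ vertices in total, then
\begin{equation}\label{eq:gain}
F\le n^{1-38\gamma}\qquad\text{and}\qquad F-2t\ge n^{1-39.5\gamma}.
\end{equation}

\emph{The absorber.} Consider the first $\lfloor\beta n\rfloor$ vertices of $T$. At least half of them have at most one child in this segment. By Fact~\ref{fact:dfs}(a) and a greedy choice, the segment contains $3h$ vertices $z$, called \emph{slots}, which either are all leaves of $T$ or all have exactly one child $z^+$. We can ensure that the sets $\{z^-,z\}$, or $\{z^-,z,z^+\}$, are disjoint, lie in the segment, and avoid the root. Put $k=1$ in the first case and $k=2$ in the second.

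We reserve $3kh+2t$ colours as follows.
\begin{itemize}
\item If $k=2$, reserve $3h+t$ disjoint pairs $(a,a')$ of distinct colours with $aa'=g$. These exist since each such pair meets at most two others. Put the graph from Fact~\ref{fact:template} between the slots and these pairs, and let $A$ be the set of flexible pairs.
\item If $k=1$, reserve any $3h+2t$ colours. Put the graph from Fact~\ref{fact:template}, with $2t$ in place of $t$, between the slots and these colours. Let $A$ consist of $\lfloor h/2\rfloor$ disjoint ordered pairs of distinct flexible colours.
\end{itemize}
In either case, deleting the colours of any $t$ pairs in $A$ leaves a perfect matching.

If $k=1$, let $D_{z^-}$ consist of $1$ and the colours adjacent to the slot $z$. If $k=2$, let it consist of $1$, $g$ and the first entries of the pairs adjacent to $z$; these elements are distinct. Let $C$ consist of the unreserved colours that satisfy (A3). Condition (A3) excludes $O(h/\sqrt n)\le\sqrt n$ colours, so $m\ge n-\beta n$.

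\emph{Running the process.} We use setting (I). The steps are all non-root vertices except the slots, their children, and the vertices in blocks. If $k=2$, we put $\phi(z^+)=\phi(z^-)g$ for each slot $z$. Each child $x$ of $z^+$ then has $y(x)=z^-$ and $e_x=g$. Assumption (A1) is clear, and (A2) follows from parts (a) and (b) of Fact~\ref{fact:dfs}.

The number of steps is $n-1-3kh-F\le m-(F-2t)+\sqrt n$. By \eqref{eq:colour} and \eqref{eq:gain}, colour weights stay below $n^{40\gamma}<W$. We claim that, with overwhelming probability,
\begin{equation}\label{eq:room}
w(v)\le n^{3\gamma}\quad\text{for all positions $v$ at all times.}
\end{equation}
For the first $0.6n$ steps this follows from \eqref{eq:position}, since $r\le m$.

Let $C_0\su C$ consist of the colours that are not near-symmetries, so $|C_0|\ge\delta n/2$. Apply Lemma~\ref{lem:sums} to $\sum_{s\in C_0}\alpha(s)w(us)$. It shows that each step of shape $\{1\}$ chooses a colour in $C_0$ with conditional probability $\Omega(\delta)$. By (A1) and (A2), the first $n/2$ steps include $\Omega(n/\Delta^2)$ steps $y$ for which there are regular steps $x',x$ with $y(x')=y$ and $y(x)=x'$. By Fact~\ref{fact:mart}(a), $\Omega(\delta n/\Delta^2)$ of these $y$ choose a colour $s\in C_0$.

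Fix such a $y$ and any position $v$, and put $z=\phi(y)^{-1}v$. The terms of $x$ and $x'$ in \eqref{eq:position} have numerators $r(z)$ and $r(sz)$. If both exceeded $(1-\delta/2)n$, then $sS$ and $S$ would each contain more than $(1-\delta/2)n$ elements of the $n$-element set $szS^{-1}$. This would make $s$ a near-symmetry. So one of the two numerators is at most $m-\delta n/4$. Each term arises from at most two steps $y$. After $0.6n$ steps, the sum in \eqref{eq:position} is therefore always at most $1-\Omega(\delta^2/\Delta^2)$. This proves \eqref{eq:room}, and shows that the process performs every step.

We also apply Lemma~\ref{lem:sums} to the sums
\[
\sum_{(a,a')\in A}w(ua)w(ua')\qquad\text{and}\qquad\sum_{(a,a')\in A}\ \prod_{d\in D}w(uad),
\]
for $u\in G$ and $D\su S_1^2$ with $|D|\le5$. At the end, each is at least $h/3$. By \eqref{eq:room}, each has at least $n^{1-37\gamma}$ nonzero terms. Fix a run with all these properties.

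\emph{Embedding the blocks.} Let $B$ be the set of unreserved colours that are still unused. Then
\[
|B|=F-2t+1=1+\sum_Z(|Z|-2),
\]
where $Z$ runs over the connected blocks. Order the blocks by the depth of their top vertices. In each connected block, mark the grandchild of the top if there is one, and otherwise mark any child of the top. Distribute $B$ among the unmarked non-top vertices of the connected blocks and the marked vertex of the first connected block.

Each block now receives a new pair $(a,a')\in A$. A twin block uses $a$ and $a'$ on its two vertices. A connected block uses $a$ on its top vertex, and hands $a'$ to the marked vertex of the next connected block. The colour handed on by the last connected block is left unused.

Relative to its top, the positions in a connected block are distinct unless the marked vertex has one of at most three bad colours. We avoid these for the first block when distributing $B$, and for each later block when choosing the pair for the connected block before it. The positions of the current block then have the form $\{ua,ua'\}$ or $uaD$, where $u$ and $D$ are already known. At least $n^{1-37\gamma}$ pairs give positions not hit by the process. Only $O(F)$ of these pairs are excluded by earlier blocks or by bad colours. By \eqref{eq:gain}, we can embed all the blocks.

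Exactly $t$ pairs of $A$ have now been taken. Match the slots with the remaining reserved colours or pairs. If $z$ is matched with $a$ or with $(a,a')$, put $\phi(z)=\phi(z^-)a$. This position was set aside at step $z^-$. If $k=2$, the vertex $z^+$ receives the colour $a^{-1}g=a'$. This completes the embedding.
\end{proof}

\section{Rearrangement on trees}\label{sec:final}

One case remains.

\begin{prop}\label{prop:unpopular}
If no element is popular, then $T$ has an embedding.
\end{prop}

We first deduce the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If at least $(1-\delta)n$ elements of $S$ are near-symmetries, apply Fact~\ref{fact:subgroup} and Proposition~\ref{prop:subgroup}. Otherwise apply Proposition~\ref{prop:popular} or Proposition~\ref{prop:unpopular}, according to whether there is a popular element.
\end{proof}

For the rest of the paper, assume that no element is popular. Put $\tau=\gamma/10$. By Fact~\ref{fact:dfs}(c), some vertex $\rho$ has a subtree which is a final segment of size $M$, where $n^\tau\le M\le2\Delta n^\tau$. For $j\ge1$ let $m_j=\lfloor n^{(1-\tau)^j}\rfloor$, and let $J=O(1)$ be the first index with $m_J\le n^{\tau/10}$. Put
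\[
m_0=n-M-\sum_{j=1}^Jm_j,\qquad b_j=\lfloor m_j^{1-2\tau}\rfloor\quad(0\le j<J),\qquad b_{-1}=b_J=0.
\]
Partition $S$ uniformly at random into sets $X_0,\dots,X_J,X'$ of sizes $m_0,\dots,m_J,M$. Let $\mu_k$ be the distribution of the product of a uniformly random sequence of $k$ distinct elements of $X'$. Part (c) of the next lemma is close to \cite[Lemma 2.1]{KW2}.

\begin{lem}\label{lem:pools}
With high probability the partition has the following properties.
\begin{enumerate}
\item[(a)] Each $g\ne1$ is the product of $O(n^{-100\tau}m_j+\log^2n)$ ordered pairs of distinct elements of $X_j$.
\item[(b)] Consider words of length at most $8$ in the elements of the sets $X_j$ with $m_j\le M^3$ and their inverses. No such word in which some element occurs exactly once has value $1$.
\item[(c)] For $1\le k<M$ and $z\in G$, we have $\mu_k(z)\le\binom Mk^{-1}+n^{-1/4}$.
\end{enumerate}
\end{lem}
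\begin{proof}
For each of the at most $n^2$ relevant $g$, fewer than $n^{1-100\tau}$ elements of $S$ are first entries of a pair as in (a). So (a) follows from the Chernoff bound for hypergeometric variables.

In (b) there are $O(M^{24})$ words. Each has value $1$ with probability $O(1/n)$, as we see by exposing last an element that occurs once.

For (c), take two independent sequences as in the definition of $\mu_k$. Let $\eta_k$ be the probability, given $X'$, that they use different sets and have equal products. The same exposure argument gives $\mathbb E\eta_k=O(1/n)$. So with high probability $\eta_k\le n^{-1/2}$ for all $k$. Now (c) follows from $\mu_k(z)^2\le\eta_k+\mu_k(z)\binom Mk^{-1}$.
\end{proof}

Remove the root and the proper descendants of $\rho$ from the depth-first order. Divide the remaining $n-M$ vertices into consecutive segments $T_0,\dots,T_J$ with $|T_j|=m_j+b_{j-1}-b_j$. In $T_j$, choose $b_{j-1}$ \emph{forced} vertices, whose parents lie in $T_j$ and whose pairwise distances exceed $10$. A greedy choice works, by Fact~\ref{fact:dfs}(a) and since $b_{j-1}=O(m_j^{1-\tau})$ and $m_j^\tau\ge\Delta^{20}$. The other $m_j-b_j$ vertices of $T_j$ are \emph{free}.

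Put the root at $1$. For $j=0,\dots,J-1$, stage $j$ runs as follows. First assign the $b_{j-1}$ unused colours of $X_{j-1}$ to the forced vertices of $T_j$ (with $X_{-1}=\emptyset$). Then take the free vertices of $T_j$ in order, placing each together with its forced child if it has one. Choose its colour uniformly among the unused colours of $X_j$ that give unused positions. Stop if there are fewer than $b_j/2$ choices. Let $Y$ be the set of positions used so far, and write $|f|=\sum_vf(v)$.

\begin{lem}\label{lem:crowd}
Fix a partition as in Lemma~\ref{lem:pools}, and a family of $n^{O(1)}$ functions $f:G\to[0,1]$, each with support of size $n^{O(1)}$. With overwhelming probability, the following hold for all $f$ in the family and all $u\in G$, throughout each stage $i<J$.
\begin{enumerate}
\item[(a)] If $|f|\le m_i$, then $\sum_{v\in Y}f(u^{-1}v)=o(b_i)$.
\item[(b)] If $|f|\le M^2$, then $\sum_{v\in Y}f(u^{-1}v)\le M^{3/4}$.
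\end{enumerate}
\end{lem}
\begin{proof}
We bound the contribution of one segment $T_j$. By Fact~\ref{fact:dfs}(a), all but $O(\Delta^3\log n)$ vertices $x\in T_j$ have their three nearest ancestors in $T_j$. For such an $x$, let $y_1,y_2,y_3$ be the last three free vertices on the path from the root to $x$, and let $s_1,s_2,s_3$ be their colours. Then
\[
\phi(x)=\phi(y_1^-)\,s_1e_1s_2e_2s_3e_3.
\]
Here $e_1,e_2,e_3\in X_{j-1}\cup\{1\}$ are known at the start of the stage, and at most one of them differs from $1$. Let
\[
\Lambda=\max\sum_{s_1,s_2,s_3\in X_j}f(u's_1e_1s_2e_2s_3e_3),
\]
where the maximum is over $u'\in G$ and all such $e_1,e_2,e_3$.

For $0\le k\le3$, define $F_{x,k}$ as follows. Keep the actual values of $s_1,\dots,s_k$, and sum $f(u^{-1}\phi(y_1^-)s_1e_1s_2e_2s_3e_3)$ over all values of $s_{k+1},\dots,s_3$ in $X_j$. Multiply by $(2/b_j)^{3-k}$, and take the minimum with $1$. Thus $F_{x,3}=f(u^{-1}\phi(x))$ and $F_{x,0}\le8\Lambda/b_j^3$.

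Each colour is chosen with conditional probability at most $2/b_j$. So just before $y_k$ is placed, the expectation of $F_{x,k}$ is at most $F_{x,k-1}$. Each vertex serves as $y_k$ for $O(\Delta^3)$ vertices $x$. Apply Fact~\ref{fact:mart}(b) for $k=3,2,1$, with a local union bound using $\Gamma=S_1^4(\operatorname{supp}f)^{-1}$. The contribution of $T_j$ is then
\begin{equation}\label{eq:contribution}
O\big(m_j^{6\tau-2}\Lambda+\Delta^3\log^2n\big).
\end{equation}

We bound $\Lambda$ in two ways. Since $e_1=1$ or $e_2=1$, two of the letters $s_k$ are adjacent. There are at most $2m_j$ choices for this pair in which the letters are equal or have product $1$, and each contributes at most $|f|$. For the other choices, fix the third letter and use Lemma~\ref{lem:pools}(a). This gives $\Lambda=O(m_j|f|(n^{-100\tau}m_j+\log^2n))$. Hence, if $|f|\le L\le m_j$, then \eqref{eq:contribution} is
\begin{equation}\label{eq:large}
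O\big(Ln^{-94\tau}+(L^{6\tau}+\Delta^3)\log^2n\big).
\end{equation}
Taking $L=m_i$ and summing over $j\le i$ proves (a).

For (b), use \eqref{eq:large} with $L=M^2$ when $m_j\ge M^2$, and use the trivial bound $|T_j|\le2m_j$ when $m_j\le M^{0.7}$. In the remaining range we have $m_{j-1}\le M^3$. By Lemma~\ref{lem:pools}(b), two triples of distinct letters that give the same product are then permutations of each other. So $\Lambda\le6|f|+3m_j^2$, and \eqref{eq:contribution} is $O(M^{0.6+12\tau})$. The total over all $j$ is $O(M^{0.7})$, which proves (b).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:unpopular}]
Put $\theta_k=2/M$ for $k\in\{1,M-1\}$, and $\theta_k=3/M^2$ for $1<k<M-1$. By Lemma~\ref{lem:pools}(c), we may assume $\mu_k\le\theta_k$. Let $f_k(z)=\mu_k(z)/\theta_k$ if $\mu_k(z)\ge n^{-2}$, and $f_k(z)=0$ otherwise. Then $|f_k|\le M^2$, and the support of $f_k$ has size at most $n^2$. Apply Lemma~\ref{lem:crowd} to the functions $f_k$ and to the indicator functions of the sets $X_ib$ and $(X_J\cup X')b$, for $i<J$ and $b\in S_1$.

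Whenever a free vertex is placed in stage $i$, more than $b_i$ colours of $X_i$ are unused. By Lemma~\ref{lem:crowd}(a), only $o(b_i)$ of them are blocked. So with high probability all these stages are completed. Let $Y$ now be the set of positions at the end of stage $J-1$.

We finish without checking for collisions. Give the unused colours of $X_{J-1}$ to the forced vertices of $T_J$. Give the colours of $X_J$ to its free vertices in uniformly random order. Colour the $M-1$ proper descendants of $\rho$ by a uniformly random injection into $X'$. All colours are distinct, so it suffices to show that each of three kinds of collision has probability $o(1)$.

\emph{A vertex of $T_J$ meets a position used before.} The earlier stages do not depend on how $X_J\cup X'$ is split. Condition on those stages and on this union, assuming Lemma~\ref{lem:crowd}(b) for the sets $(X_J\cup X')b$. The colours of the free vertices of $T_J$ are then drawn uniformly without replacement from $X_J\cup X'$. Each draw causes a collision with probability at most $2(M^{3/4}+|T_J|)/M$. There are $m_J\le M^{1/10}$ draws, so the total is $o(1)$.

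\emph{A proper descendant of $\rho$ meets $Y\cup\phi(T_J)$.} Condition on the partition and on all positions up to and including those of $T_J$. If $x$ lies $k$ levels below $\rho$, then $\phi(\rho)^{-1}\phi(x)$ has distribution $\mu_k$. By Lemma~\ref{lem:crowd}(b) for $f_k$, the vertex $x$ collides with probability at most
\[
\theta_k(M^{3/4}+|T_J|)+1/n.
\]
At most $\Delta+1$ vertices have $k\in\{1,M-1\}$. The total is therefore $O(\Delta M^{-1/4})=o(1)$.

\emph{Two proper descendants of $\rho$ meet.} Without conditioning, their colours form a uniformly random injection into $S$. For any two of these vertices, the colour of one does not occur on the path from $\rho$ to the other. Exposing that colour last shows that they collide with probability at most $1/(n-M)$. The total is $O(M^2/n)=o(1)$.

Thus with high probability we obtain an embedding of $T$.
\end{proof}

\end{document}
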